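\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tm}{{\tilde m}}
\newcommand{\trho}{{\tilde\rho}}
\newcommand{\ta}{{\tilde\alpha}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Straightening and gluing]{Straightening and gluing \\ of quasi-periodic canonical systems}
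\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectrum of an analytic quasi-periodic system can be cut into pieces and reassembled. For Diophantine frequencies, a part of the spectrum bounded by two maxima of the Lyapunov exponent in gaps is, after a conformal change of the spectral parameter, the whole spectrum of an analytic quasi-periodic Jacobi matrix, and the transfer matrices are analytically conjugate. Conversely, any finitely many such Jacobi matrices can be glued into one analytic quasi-periodic potential on the line. Between any two gaps, every system is conjugate to a Schr\"odinger equation. We assume no smallness and no reflectionless property, and the number of frequencies is arbitrary. We also find the exact arithmetic condition under which the first statement holds.
\end{abstract}

\maketitle

\section{Introduction}

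Schr\"odinger, Dirac and Jacobi operators are studied in parallel through their transfer matrices, and canonical systems give them a common language. That language does not make the classes equivalent. As Bessonov, Luki\'c and Yuditskii point out \cite{BLY1}, the Schr\"odinger and Dirac gauges are not universal. For reflectionless almost periodic operators, a closer relation comes from inverse spectral theory \cite{MO,SY,BLY2}. There the spectrum is encoded by a comb domain. The positions of its teeth are the frequencies, their heights are parameters, and a finite set of teeth serves equally well for a Jacobi matrix and for a Schr\"odinger operator. This theory does not reach operators with a positive Lyapunov exponent on the spectrum, or with spectrum of zero measure.

The purpose of this paper is to show that combs can be cut and reassembled for arbitrary analytic quasi-periodic systems, whatever their spectral type, and that the transfer matrices follow these operations up to analytic conjugacy.

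Let $\T^d=\R^d/\Z^d$ and fix $\omega\in\R^d$ with rationally independent coordinates. Our arithmetic condition is
\begin{equation}\label{arith}
\lim_{\ell\in\Z^d,\ |\ell|\to\infty}\frac{\log|\ip{\ell}{\omega}|}{|\ell|}=0.
\end{equation}
It holds for every Diophantine $\omega$. A vector $m\in\Z^d$ with $\rho=\ip m\omega>0$ defines a cross-section
\[
C_m=\{\theta\in\T^d:\ip m\theta\in\Z\}
\]
of the flow $\theta\mapsto\theta+x\omega$. The return time is $1/\rho$ and the return map is the translation by $\alpha=\omega/\rho$. A function of $(z,\theta)$ is called \emph{analytic} if it is jointly real-analytic and holomorphic in $z$. It is called \emph{real} if $f(\bar z,\theta)=\overline{f(z,\theta)}$. Matrices act on columns.

\begin{definition}\label{deffamily}
A \emph{monotonic family} on $C_m$ is a real analytic map $A:\C\times C_m\to\SL(2,\C)$ with $\|A(z,\theta)\|\le Ce^{C|z|}$ and the following property. For every $z\in\C_+$, the M\"obius maps of the matrices $A(z,\theta)$ send $\C_+$ into itself, and for some $n$, those of
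\[
A^{(n)}(z,\theta)=A(z,\theta+(n-1)\alpha)\cdots A(z,\theta)
\]
send $\C_+\cup\R\cup\{\infty\}$ into $\C_+$.
\end{definition}

Up to conventions, this is the $j$-monotonicity of \cite{BLY1}. The main example is the transfer matrix over $[0,1/\rho]$ of a canonical system
\[
Y'(x)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\bigl(zP(\theta+x\omega)+Q(\theta+x\omega)\bigr)Y(x).
\]
Here $P\ge0$ and $Q$ are real symmetric and analytic on $\T^d$, and no nonzero solution satisfies $PY=0$ on a half-line. This includes Dirac operators. With $Y=(y,y')^\top$, it includes the equation $-y''+V(\theta+x\omega)y=zy$, and then we speak of the \emph{Schr\"odinger family} of $V$. A \emph{Jacobi family} is given by analytic functions $a>0$ and $b\in\R$ on $C_m$:
\begin{equation}\label{jacobi}
\begin{gathered}
(J_\theta y)_n=a(\theta+(n-1)\alpha)y_{n-1}+b(\theta+n\alpha)y_n+a(\theta+n\alpha)y_{n+1},\\
A=\begin{pmatrix}(z-b)/a&-1/a\\ a&0\end{pmatrix}.
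\end{gathered}
\end{equation}

The \emph{spectrum} $\Sigma\subset\R$ of a monotonic family is the set of $z$ for which the cocycle $A(z,\cdot)$ is not uniformly hyperbolic. For the operators above it is the usual spectrum \cite{Jo,DF}. The components of $\R\setminus\Sigma$ are the \emph{gaps}. We normalize the Lyapunov exponent and the density of states per unit of flow time,
\[
L(z)=\rho\lim_{n\to\infty}\frac1n\int_{C_m}\log\|A^{(n)}(z,\theta)\|\,d\theta,\qquad \nu=\frac1{2\pi}\Delta L .
\]
Let $\Theta$ be holomorphic in $\C_+$ with $\Im\Theta=L$. If $\nu\neq0$, then $\Theta$ is a conformal map onto a domain $\Pi$ which is invariant under upward translations. This is the \emph{comb} of the family, defined up to a horizontal shift; compare \cite{JM,EY,HR}.

\begin{definition}
A \emph{window} is an interval $I=[x_-,x_+]$ with $x_\pm\notin\Sigma$ and $\nu(I)>0$. It is \emph{proper} if $L'(x_-)<0<L'(x_+)$. We write $\xi_\pm=\Re\Theta(x_\pm)$.
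\end{definition}

The function $L$ is strictly concave in each gap, and its maximum there, if attained, is the tip of a tooth of $\Pi$. The part of the spectrum between two such maxima is cut out by a proper window.

We need to compare families on different cross-sections. Put $X=\R^d/\R\omega$, and define $\pi_m:X\to C_m$ by $\pi_m\theta=\theta-\ip m\theta\alpha$. As usual, $A^{(-n)}(z,\theta)=A^{(n)}(z,\theta-n\alpha)^{-1}$. For $\gamma\in\Z^d$, the transfer matrix from $\pi_m\theta$ to $\pi_m(\theta+\gamma)$ is
\[
A_\gamma(z,\theta)=A^{(-\ip m\gamma)}(z,\pi_m\theta),\qquad\theta\in X .
\]
For $d=2$, this is the $\Z^2$-action used in the renormalization of cocycles \cite{AK}.

\begin{definition}
A family $A$ on $C_m$ is \emph{conjugate on $I$} to a family $\tilde A$ on $C_\tm$ if
\begin{equation}\label{conj}
\tilde A_\gamma(\phi(z),\theta)\,N(z,\theta)=\varepsilon_\gamma\,N(z,\theta+\gamma)\,A_\gamma(z,\theta),\qquad\gamma\in\Z^d,
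\end{equation}
where $\phi$ is a real conformal map on a complex neighborhood $W$ of $I$, increasing on $I$, the map $N:W\times X\to\SL(2,\C)$ is real and analytic, and $\varepsilon:\Z^d\to\{\pm1\}$ is a character.
\end{definition}

This is a gauge transformation which is allowed to depend on $z$, combined with a change of the spectral parameter. It preserves the spectral theory in the window. Let $\mu_\theta$ be the spectral measure of the Weyl matrix \eqref{weyl}, and let $H_\theta$ be multiplication by the variable in $L^2(\mu_\theta)$. In the Schr\"odinger, Dirac and Jacobi cases, $H_\theta$ is unitarily equivalent to the whole-line operator with phase $\pi_m\theta$.

\begin{proposition}\label{invariants}
If \eqref{conj} holds, then $\tilde L\circ\phi=L$ and $\tilde\Sigma\cap\phi(W)=\phi(\Sigma\cap W)$. For every $\theta$, the part of $\tilde H_\theta$ in $\phi(I)$ is unitarily equivalent to the function $\phi$ of the part of $H_\theta$ in $I$.
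\end{proposition}

Our first result says that the nearest-neighbor tight-binding description of an isolated part of the spectrum can be made exact.

\begin{theorem}[straightening]\label{straight}
Assume \eqref{arith}, and let $I$ be a proper window of a monotonic family $A$. Then $\nu(I)=\ip\tm\omega$ for some $\tm\in\Z^d$, and $A$ is conjugate on $I$ to a Jacobi family on $C_\tm$. The whole spectrum of that Jacobi family is $\phi(\Sigma\cap I)$, and its comb is
\[
S=\{w\in\Pi:\ \xi_-<\Re w<\xi_+\}.
\]
\end{theorem}

To state the converse, take Jacobi families $J^1,\dots,J^g$ on arbitrary cross-sections $C_{m_1},\dots,C_{m_g}$. Let $\Sigma_j$, $L_j$, $\Pi_j$ be their spectra, Lyapunov exponents and combs, and let $[e_j^-,e_j^+]$ be the convex hull of $\Sigma_j$. Put $\xi_g=0$ and $\xi_{j-1}=\xi_j-\pi\ip{m_j}\omega$, and place $\Pi_j$ in the strip $\xi_{j-1}<\Re w<\xi_j$. Choose any heights such that
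\begin{equation}\label{heights}
h_j>L_j(e_j^+)\quad(1\le j\le g),\qquad h_j>L_{j+1}(e_{j+1}^-)\quad(1\le j<g),
\end{equation}
and form the domain
\begin{equation}\label{bigcomb}
\Pi_*=\bigcup_{j=1}^g\Bigl(\Pi_j\cup\{\xi_j+it:t>h_j\}\Bigr)\cup\{w:\Re w>0,\ \Im w>0\}.
\end{equation}

\begin{theorem}[gluing]\label{glue}
Assume \eqref{arith}. There is an analytic $V:\T^d\to\R$ whose Schr\"odinger family has the comb $\Pi_*$. Each $J^j$ is conjugate to this family, by a map $\phi_j$, on a window containing $\Sigma_j$. The spectrum of the Schr\"odinger operator is
\[
\phi_1(\Sigma_1)\cup\dots\cup\phi_g(\Sigma_g)\cup[0,\infty),
\]
with disjoint parts listed from left to right. At positive energies all solutions are bounded.
\end{theorem}

If every $J^j$ has constant coefficients, we recover the finite-gap potentials with prescribed frequencies and heights of teeth. In general, each bounded band of finite-gap theory is replaced by an arbitrary Jacobi family. The same construction shows that the Schr\"odinger gauge is universal locally in the spectral parameter.

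\begin{theorem}\label{universal}
Assume \eqref{arith}. Every monotonic family is conjugate, on any window, to the Schr\"odinger family of some analytic $V:\T^d\to\R$.
\end{theorem}

The arithmetic condition in the straightening theorem cannot be weakened.

\begin{theorem}\label{sharp}
If \eqref{arith} fails, then there are an analytic $V:\T^d\to\R$ and a proper window $I$ on which the Schr\"odinger family of $V$ is not conjugate to any Jacobi family with spectrum in $\phi(I)$.
\end{theorem}

We give three consequences. The first extends the free choice of heights in the Marchenko--Ostrovskii parametrization \cite{MO} to operators which need not be reflectionless.

\begin{corollary}\label{corjacobi}
In the setting of Theorem~\ref{glue}, there is a Jacobi family on $C_{m_1+\dots+m_g}$ with the comb $\Pi_*\cap\{\Re w<0\}$, to which each $J^j$ is conjugate on a window containing $\Sigma_j$. In particular, suppose that the Lyapunov exponent of a Jacobi family has a maximum inside a gap. Then this maximum can be changed to any number exceeding the values of $L$ at both ends of the gap, while the rest of the comb is kept.
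\end{corollary}

The second concerns the almost Mathieu operator, for which $\omega=(\omega_1,1)$, $m=(0,1)$, $a=1$ and $b=2\lambda\cos2\pi\theta_1$ with $\lambda>0$. Its first part is an exact form of the nesting seen in the Hofstadter butterfly.

\begin{corollary}\label{coramo}
Assume \eqref{arith}, and let $\Sigma$ be the almost Mathieu spectrum.
\begin{enumerate}[(a)]
\item The part of $\Sigma$ between any two distinct gaps is mapped by an analytic diffeomorphism onto the whole spectrum of a Jacobi family, to which the almost Mathieu family is conjugate there.
\item There are an analytic $V:\T^2\to\R$ and an increasing analytic map $\phi$ such that $-d^2/dx^2+V(\theta+x\omega)$ has spectrum $\phi(\Sigma)\cup[0,\infty)$. For every $\theta$, its negative part is unitarily equivalent to the function $\phi$ of the almost Mathieu operator with phase $\theta_1-\omega_1\theta_2$. Its Lyapunov exponent on $\phi(\Sigma)$ is $\max(0,\log\lambda)$.
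\end{enumerate}
\end{corollary}

A periodic potential with finitely many gaps is algebro-geometric \cite{Ho,Du}. One-gap potentials outside the quasi-periodic class were studied in \cite{DZZ}. The third consequence is that the periodic theorem fails already for analytic quasi-periodic potentials.

\begin{corollary}\label{corgaps}
Let $\omega=(\omega_1,\omega_2,1)$ be Diophantine and let $g\ge1$. There is an analytic $V:\T^3\to\R$ whose spectrum is the disjoint union of $g$ compact intervals and a half-line, with $L>0$ on the compact intervals. In particular, $V$ is not algebro-geometric.
\end{corollary}

\begin{remark}
Several earlier constructions relate different quasi-periodic systems. Helffer and Sj\"ostrand \cite{HS} renormalize clusters of the Harper spectrum in a semiclassical regime. Monodromization \cite{BF,FK} and the renormalization of \cite{AK} are exact, and they produce cocycles which are not in general the transfer matrices of an operator with a new spectral parameter. You and Zhou \cite{YZ} embed an individual analytic cocycle close to a constant into a linear flow. Theorems~\ref{straight}--\ref{universal} have no small parameter, hold on a whole window at once, and produce self-adjoint operators. They do not describe which combs occur for a single piece, and they do not give $a\equiv1$.
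\end{remark}

The name of Theorem~\ref{straight}, and the idea of attaching a standard exterior to a local object, come from the straightening of polynomial-like maps by Douady and Hubbard \cite{DH}. On a loop around a window, condition \eqref{arith} makes the cocycle constant and diagonal. We continue this diagonal model to a new exterior and solve a Riemann--Hilbert problem on the loop. Solvability is proved by a vanishing lemma in the spirit of \cite{Zh}. It uses only the positivity of the spectral measure, which survives conformal changes of variable. The potential is then extracted by Krichever's argument for Baker--Akhiezer functions \cite{KN,SW}. Toeplitz operators built from Weyl functions on a loop around the spectrum were used by Kotani \cite{Ko} and in \cite{ZKX} to construct isospectral flows.

\section{Combs and Weyl matrices}

We use standard facts about uniform hyperbolicity \cite{Jo,DF}. For $z\in\C\setminus\Sigma$ and $\theta\in X$, let $E_+(z,\theta)$ and $E_-(z,\theta)$ be the lines at $\pi_m\theta$ which are contracted in forward and backward time. They are transversal, real for real $z$, and satisfy $A_\gamma E_\pm(z,\theta)=E_\pm(z,\theta+\gamma)$. They are analytic, because they are fixed points of uniform contractions which persist for complex $\theta$. On $\C\setminus\Sigma$, the function $L$ is positive and harmonic, and it is the uniform rate of contraction. For $z\in\C_+$, Definition~\ref{deffamily} provides invariant cones, so $E_\pm$ is spanned by $(s_\pm,1)^\top$ with $s_+\in\C_-$ and $s_-\in\C_+$.

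The following facts are familiar in special cases \cite{JM,HR}.

\begin{lemma}\label{comb}
Let $I$ be a window. Then $\Re\Theta'>0$ in $\C_+$, the map $\Theta$ is univalent, and $\Pi+it\subset\Pi$ for $t>0$. The map $\Theta$ continues across every gap, where $\Theta'=iL'$ and $L''<0$. Moreover, $\xi_+-\xi_-=\pi\nu(I)$, and $\Pi$ contains a half-strip $\{\xi_-<\Re w<\xi_+,\ \Im w>h\}$.
\end{lemma}

\begin{proof}
The function $L$ is subharmonic, $L(\bar z)=L(z)$, and $0\le L\le C(1+|z|)$. Differentiating its Hadamard representation gives
\[
-i\Theta'(z)=c+\int\Bigl(\frac1{z-t}+\frac t{1+t^2}\Bigr)d\nu(t),\qquad c\in\R .
\]
This implies $\Re\Theta'>0$, hence univalence in the convex domain $\C_+$. It also implies the statements about gaps and the formula for $\xi_+-\xi_-$.

The function $v=i/\Theta'$ maps $\C_+$ into itself, so $|v'|\le\Im v/\Im z$ by the Schwarz--Pick lemma. Therefore the hyperbolic speed $|v|/\Im z$ does not increase along solutions of $\dot z=v(z)$, and these solutions exist for all $t>0$. Since $\Theta(z(t))=\Theta(z(0))+it$, we get $\Pi+it\subset\Pi$. The half-strip is obtained by translating upward the image of a semicircle from $x_-$ to $x_+$.
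\end{proof}

Note that for $x$ in a gap,
\begin{equation}\label{side}
\Re\Theta(x+iy)=\Re\Theta(x)-yL'(x)+O(y^2).
\end{equation}
By a \emph{thin rectangle over $I$} we mean $U=(x_--\delta,x_++\delta)\times(0,\delta')$ with small $\delta,\delta'>0$. Since $\Re\Theta$ increases along horizontal lines, $\Theta(U)$ is bounded. As $z\in U$ approaches $\R$, all limit points of $\Theta(z)$ lie in the strip $\xi_-\le\Re w\le\xi_+$ and outside $\Pi$. All our changes of the spectral parameter come from the next lemma.

\begin{lemma}\label{chart}
Let $\Theta_*:\C_+\to\Pi_*$ be conformal, with $\Theta_*^{-1}$ bounded on bounded sets. Suppose that $\Theta(U)\subset\Pi_*$, and that $\Theta(z)$ has no limit points in $\Pi_*$ as $z\in U$ approaches $\R$. Then $\phi=\Theta_*^{-1}\circ\Theta$ continues to a real conformal map near $I$, increasing on $I$.
\end{lemma}

\begin{proof}
The map $\phi:U\to\C_+$ is bounded and univalent, and $\Im\phi\to0$ at the real side of $U$. Apply the reflection principle.
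\end{proof}

We call one side of a vertical segment in $\partial\Pi_*$ \emph{free} if each of its points has a half-neighborhood on that side contained in $\Pi_*$. By reflection, a free side corresponds under $\Theta_*$ to a real interval across which $\Im\Theta_*$ continues as an even harmonic function. The same holds for two free sides which meet at the tip of a slit.

Let $\psi_\pm$ span $E_\pm$. The \emph{Weyl matrix} is
\begin{equation}\label{weyl}
M(z,\theta)=\frac{\psi_+\psi_-^\top+\psi_-\psi_+^\top}{2\det(\psi_+,\psi_-)},\qquad\text{so that}\qquad
nMn^\top=\frac{(n\psi_+)(n\psi_-)}{\det(\psi_+,\psi_-)}
\end{equation}
for any row $n$. We have $M_{22}=1/(s_+-s_-)\in\C_+$ for $z\in\C_+$. After a constant change of basis in $\SL(2,\R)$, the same argument applies to $nMn^\top$ for every nonzero $n\in\R^2$. Thus $M$ is a matrix Herglotz function. Its measure $\mu_\theta$ is supported on $\Sigma$.

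By a \emph{disk around $I$} we mean a smoothly bounded Jordan domain $\Delta\supset I$, symmetric with respect to $\R$, with $\overline\Delta\cap\Sigma\subset I$.

\begin{lemma}\label{positive}
Let $\Delta$ be a disk around $I$. Let $\phi$ be real, conformal and increasing near $\overline\Delta$, and let $n$ be a real holomorphic row near $\overline\Delta$. Then
\[
-\frac1{2\pi i}\oint_{\partial\Delta}nMn^\top\,d\phi=\int_I\phi'(t)\,n(t)\,d\mu_\theta(t)\,n(t)^\top\ge0 .
\]
If this number is zero, then $nMn^\top$ is holomorphic in $\Delta$.
\end{lemma}

\begin{proof}
The function $nMn^\top$ differs from $\int_I(t-z)^{-1}n(t)\,d\mu_\theta(t)\,n(t)^\top$ by a function holomorphic near $\overline\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{invariants}]
Let $2\Z^d$ act on $\R^d\times\C^2$ by $(\theta,v)\mapsto(\theta+\gamma,A_\gamma(z,\theta)v)$. The quotient is a vector bundle over the compact torus $\R^d/2\Z^d$. The flow $(\theta,v)\mapsto(\theta+x\omega,v)$ on it is a finite cover of the suspension of $A(z,\cdot)$. By \eqref{conj}, $N$ is an isomorphism between this flow and the corresponding flow for $\tilde A(\phi(z),\cdot)$. So it preserves uniform hyperbolicity, the Lyapunov exponent and the lines $E_\pm$. Hence $\tilde M(\phi(z),\theta)=NMN^\top$. By Stieltjes inversion, $\tilde\mu_\theta$ on $\phi(I)$ is the image under $\phi$ of $\phi'N\,d\mu_\theta\,N^\top$. Since $N$ is invertible, the unitary equivalence follows.
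\end{proof}

Conjugacies will arise in the following form. Put $\trho=\ip\tm\omega$ and $\ta=\omega/\trho$. Suppose that $\hat N(z,\theta)\in\SL(2,\C)$ is real and analytic for $z$ near $I$ and $\theta\in\R^d$ with $\ip\tm\theta\in\Z$, and that
\begin{equation}\label{lifted}
\hat N(z,\theta+\ta)=\tilde A(\phi(z),\theta)\hat N(z,\theta),\qquad
\hat N(z,\theta+\gamma)A_\gamma(z,\theta)=\varepsilon_\gamma\hat N(z,\theta).
\end{equation}
Then substitution shows that $N(z,\theta)=\hat N(z,\theta-\ip\tm\theta\ta)$ satisfies \eqref{conj}.

\section{Floquet solutions on a loop around a window}

This section contains the only use of \eqref{arith}. We write $\sigma_3=\diag(1,-1)$ and $Z^{\sigma_3}=\diag(Z,Z^{-1})$.

\begin{proposition}\label{floquet}
Assume \eqref{arith}. Let $I$ be a window and let $\Delta$ be a disk around $I$. Then $\trho=\nu(I)$ equals $\ip\tm\omega$ for some $\tm\in\Z^d$. The function
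\begin{equation}\label{Z}
Z=\exp\bigl(-i(\Theta-\xi_+)/\trho\bigr)
\end{equation}
continues from $\C_+$ to a real holomorphic function with winding number one on an annular neighborhood $\mathcal A$ of $\partial\Delta$. There are a character $\varepsilon$ and a real analytic map $G=(\psi_+,\psi_-):\mathcal A\times X\to\SL(2,\C)$, with $\psi_\pm\in E_\pm$, such that
\begin{equation}\label{G}
A_\gamma(z,\theta)G(z,\theta)=\varepsilon_\gamma\,G(z,\theta+\gamma)\,Z(z)^{\ip\tm\gamma\sigma_3},\qquad\gamma\in\Z^d.
\end{equation}
\end{proposition}

\begin{proof}
If $m$ is divisible by $q$, replacing $m$ by $m/q$ and $A$ by $A^{(q)}$ changes neither $A_\gamma$ nor $L$. So we assume that $m$ is primitive. Then $\Z^d=\Lambda\oplus\Z\gamma_0$, where $\Lambda=\{\gamma:\ip m\gamma=0\}$ and $\ip m{\gamma_0}=-1$. The map $\pi_m$ identifies $X/\Lambda$ with the torus $C_m$, the vector $\gamma_0$ acts as the translation by $\alpha$, and $A_\gamma$ is the identity for $\gamma\in\Lambda$.

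Call a nowhere vanishing analytic section $\psi$ of $E_+$ over $W\times X$ a \emph{Floquet section} if
\[
A_\gamma(z,\theta)\psi(z,\theta)=\chi_\gamma(z)\psi(z,\theta+\gamma),\qquad\gamma\in\Z^d,
\]
with multipliers $\chi_\gamma$ independent of $\theta$.

\emph{Local existence.} Let $W\subset\C\setminus\Sigma$ be a small disk. If $W\cap\R=\emptyset$, start with $\psi=(s_+,1)^\top$. If $W$ is centered on $\R$, then $E_+$ is close to a real line, and we start with one of the two sections satisfying $\psi^\top\psi=1$. In both cases $\psi(z,\theta+\gamma)=\pm\psi(z,\theta)$ for $\gamma\in\Lambda$. Hence
\[
A_{\gamma_0}(z,\theta)\psi(z,\theta)=c(z,\theta)\psi(z,\theta+\gamma_0),
\]
where $c(z,\cdot)$ is a nonvanishing function on $X/\Lambda$.

If two such sections differ by a factor $f$, their functions $c$ differ by the factor $f(\theta)/f(\theta+\gamma_0)$. This factor is homotopic to $1$ through $f(\theta)/f(\theta+t\gamma_0)$. So the homotopy class of $c(z,\cdot)$ is constant on the connected set $\C\setminus\Sigma$. It is trivial at real points, where $c$ is real. Thus $\log c$ is analytic on $W\times X/\Lambda$, and we can solve
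\[
\log c(z,\theta)=c_0(z)+f(z,\theta+\gamma_0)-f(z,\theta)
\]
by Fourier series. The nontrivial characters of $C_m$ are given by $\ell\in\Z^d\setminus\Z m$, and we may take $|\ip\ell\alpha|\le1/2$. The divisors then satisfy $|e^{2\pi i\ip\ell\alpha}-1|\ge4|\ip\ell\omega|/\rho$. By \eqref{arith}, $f$ is analytic. Then $e^f\psi$ is a Floquet section.

\emph{Patching.} For the ratio of two Floquet sections, the logarithmic derivative in $\theta$ is invariant under $\Z^d$. The image of $\Z^d$ is dense in $X$, so this derivative does not depend on $\theta$. Hence the ratio has the form
\begin{equation}\label{freedom}
f_0(z)e^{\ip{\lambda(z)}\theta},\qquad \ip{\lambda(z)}\omega=0 .
\end{equation}
Conversely, such factors preserve the Floquet property. Fix a real nonvanishing holomorphic section $v$ of $E_+(\cdot,0)$ over $\mathcal A$. For instance, multiply $(s_+,1)^\top$ by a real polynomial which cancels its poles. Over each small disk in $\mathcal A$ there is exactly one Floquet section such that $\psi(z,0)=v(z)$ and $d_\theta\psi(z,0)$ takes values in $E_-(z,0)$. By uniqueness, these sections patch to a real Floquet section $\psi$ over $\mathcal A\times X$.

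\emph{The multipliers.} The functions $\chi_\gamma$ are real, holomorphic and nonvanishing on $\mathcal A$, and multiplicative in $\gamma$. Define $\tm$ by letting $\ip\tm\gamma$ be the winding number of $\chi_\gamma$. Let $\varepsilon_\gamma$ be the sign of $\chi_\gamma$ on the right component of $\mathcal A\cap\R$. Then $\chi_\gamma=\varepsilon_\gamma e^{\ip{\eta}\gamma}$, where $\eta(z)\in\C^d$ is real on that component and increases by $2\pi i\tm$ around $\partial\Delta$.

Take $\gamma_n$ at a bounded distance from $n\omega$, with $n\to+\infty$. Then $\gamma_n$ stays bounded in $X$, and $A_{\gamma_n}$ moves backward by flow time $n+O(1)$. Comparing growth rates on $E_+$ gives $\Re\ip\eta\omega=L$. Therefore $\ip\eta\omega=-i(\Theta-\xi_+)$. Its increment around $\partial\Delta$ is $2\pi i\nu(I)$, so $\ip\tm\omega=\trho$, and $Z=e^{\ip\eta\omega/\trho}$ has the stated properties.

Finally, $\lambda=\eta-\tm\ip\eta\omega/\trho$ is single-valued, real and orthogonal to $\omega$. The section $\psi_+=e^{\ip\lambda\theta}\psi$ has multipliers $\varepsilon_\gamma Z^{\ip\tm\gamma}$. Choosing $\psi_-\in E_-$ with $\det(\psi_+,\psi_-)=1$ gives \eqref{G}.
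\end{proof}

\section{Straightening to a Jacobi matrix}

We denote the new spectral parameter by $u$. Let $D$ be a finite union of bounded, smooth, symmetric Jordan domains with disjoint closures. Let $T(u,\theta)\in\SL(2,\C)$ be real and analytic for $u$ near $\partial D$. A row $r(u)$ is \emph{admissible} at $\theta$ if it is holomorphic near $(\C\cup\{\infty\})\setminus D$ and $rT(\cdot,\theta)$ continues holomorphically to $D$.

\begin{lemma}\label{RH}
Suppose that, for every $\theta$, the only real admissible row with $r(\infty)=0$ is zero. Then for each $e\in\C^2$ there is a unique admissible row with $r(\infty)=e$. This row and the continuation of $rT$ are analytic in $(u,\theta)$, and they are real if $e\in\R^2$.
\end{lemma}

\begin{proof}
Admissibility is preserved by $r\mapsto\overline{r(\bar u)}$, so the hypothesis extends to rows which are not real. Let $P_-$ be the Cauchy projection in $L^2(\partial D)$ onto the functions which are holomorphic outside $D$ and vanish at $\infty$. For $r=e+r_0$, the problem is $P_-(r_0T)=-P_-(eT)$. An $L^2$ solution continues across $\partial D$ by the formula $r=(rT)T^{-1}$.

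The Toeplitz operator $r_0\mapsto P_-(r_0T)$ is Fredholm, and its index is zero since $\det T=1$ \cite{CG}. It is injective by hypothesis, hence invertible. It depends analytically on $\theta$, and so does its inverse. Reality follows from uniqueness.
\end{proof}

The new spectral parameter is constructed without any arithmetic condition.

\begin{lemma}\label{exterior}
Let $I$ be a proper window and $\trho=\nu(I)$. There is a conformal map $\Theta_*:\C_+\to S$ such that $\phi=\Theta_*^{-1}\circ\Theta$ continues to a real conformal map near $I$, increasing on $I$, and
\[
Z_*=\exp\bigl(-i(\Theta_*-\xi_+)/\trho\bigr)
\]
continues to a real univalent function on $\C\setminus\phi(I)$. Moreover, $|Z_*|>1$ and $Z_*(u)=u/c+O(1)$ at $\infty$, with $c>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{comb}, the open set $S$ is invariant under upward translations and coincides with a half-strip above some height. So it is a simply connected domain. Let $\Theta_*$ be a Riemann map which sends $\infty$ to the top of the half-strip. Since $I$ is proper, \eqref{side} and the monotonicity of $\Re\Theta$ give $\Theta(U)\subset S$ for a thin rectangle $U$. Lemma~\ref{chart} gives $\phi$.

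The map $\Theta$ is conformal at $x_\pm$, so $S$ contains half-neighborhoods of $\Theta(x_\pm)$. By upward invariance, the inner sides of the rays $\Theta(x_\pm)+it$, $t\ge0$, are free. They correspond to $(-\infty,\phi(x_-)]$ and $[\phi(x_+),\infty)$. The strip has width $\pi\trho$, so $Z_*$ maps $\C_+$ univalently into $\C_+$, and it is real on these half-lines. Reflection gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{straight}]
Take $\phi$ from Lemma~\ref{exterior}, a small disk $\Delta$ around $I$, and $G$, $\tm$ from Proposition~\ref{floquet}. Put $D=\phi(\Delta)$. We regard functions of $z$ as functions of $u=\phi(z)$, so that $Z=Z_*$. For $\theta\in\R^d$ with $\ip\tm\theta\in\Z$, let $\hat G(\theta)=G(\theta)Z^{\ip\tm\theta\sigma_3}$. By \eqref{G},
\begin{equation}\label{hatG}
A_\gamma(\theta)\hat G(\theta)=\varepsilon_\gamma\hat G(\theta+\gamma),\qquad\hat G(\theta+\ta)=\hat G(\theta)Z^{\sigma_3}.
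\end{equation}

\emph{Vanishing.} We check the hypothesis of Lemma~\ref{RH} for $T=\hat G^{-1}$. Let $r=(r_1,r_2)$ be real and admissible, so that $r=n\hat G$ with $n$ holomorphic near $\overline D$. By \eqref{weyl},
\begin{equation}\label{product}
r_1r_2=nMn^\top\qquad\text{near }\partial D .
\end{equation}
Suppose that $r(\infty)=0$. Then $r_1r_2=O(u^{-2})$, so its integral over $\partial D$ vanishes. By Lemma~\ref{positive}, $r_1r_2$ is entire, hence zero. Thus $n\psi_+\equiv0$ or $n\psi_-\equiv0$ near $\partial D$.

If $n\not\equiv0$, then the vector $v=(-n_2,n_1)^\top$, which is holomorphic in $D$, equals $f\psi_\pm(\cdot,\theta)$ near $\partial D$ for one of the signs and some $f\not\equiv0$. The second component of $A_\gamma v$ is holomorphic in $D$, and near $\partial D$ it equals
\[
\varepsilon_\gamma\,f\,Z^{\pm\ip\tm\gamma}\,\psi_{\pm,2}(\cdot,\theta+\gamma).
\]
Move the contour slightly so that it avoids the zeros of $f\psi_{\pm,2}(\cdot,\theta)$. If $\gamma$ is close enough to the line $\R\omega$, the winding number of the displayed function is a constant plus $\pm\ip\tm\gamma$. Among such $\gamma$, the numbers $\ip\tm\gamma$ are unbounded in both directions, because $\trho\ne0$. So the winding number can be negative, contrary to the argument principle. Hence $r=0$.

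\emph{The new cocycle.} Lemma~\ref{RH} gives real analytic matrices $F$ outside $D$ and $N_0$ in $D$ with
\[
F=N_0\hat G\ \text{ near }\partial D,\qquad
F=\begin{pmatrix}1&0\\0&1\end{pmatrix}+\frac1u\begin{pmatrix}*&p(\theta)\\ q(\theta)&*\end{pmatrix}+O(u^{-2}).
\]
By Liouville's theorem, $\det F=\det N_0=1$. By uniqueness and \eqref{hatG},
\begin{equation}\label{equiv}
F(\theta+\gamma)=F(\theta),\qquad N_0(\theta+\gamma)A_\gamma(\theta)=\varepsilon_\gamma N_0(\theta).
\end{equation}
Again by \eqref{hatG}, the two expressions
\begin{equation}\label{B}
B(u,\theta)=N_0(\theta+\ta)N_0(\theta)^{-1}=F(\theta+\ta)Z_*^{-\sigma_3}F(\theta)^{-1}
\end{equation}
agree near $\partial D$. So $B$ is entire in $u$ and is defined for $\theta\in C_\tm$. Expanding the second expression at $\infty$ gives
\[
B(u,\theta)=\frac1c\begin{pmatrix}0&p(\theta+\ta)\\-q(\theta)&u-b(\theta)\end{pmatrix}
\]
with a real-valued analytic function $b$. Since $\det B=1$, we have $p(\theta+\ta)q(\theta)=c^2$.

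Apply \eqref{product} to the second row of $F$. Since $F_{21}F_{22}=q/u+O(u^{-2})$, Lemma~\ref{positive} gives $q\le0$. Hence $q=-t^2$ with an analytic $t>0$. Put
\[
R(\theta)=\begin{pmatrix}0&1/t(\theta)\\-t(\theta)&0\end{pmatrix},\qquad a(\theta)=\frac{c\,t(\theta+\ta)}{t(\theta)}>0 .
\]
Then $R(\theta+\ta)B(u,\theta)R(\theta)^{-1}$ is the matrix \eqref{jacobi}, and $\hat N=RN_0$ satisfies \eqref{lifted} by \eqref{equiv} and \eqref{B}. This is the required conjugacy.

By Proposition~\ref{invariants}, the new spectrum in $D$ is $\phi(\Sigma\cap I)$. Outside $D$, \eqref{B} shows that the cocycle is uniformly hyperbolic with Lyapunov exponent $\trho\log|Z_*|$. So there is no further spectrum, and the Lyapunov exponent in $\C_+$ is $\Im\Theta_*$. Thus the comb is $S$.
\end{proof}

\section{Gluing into a Schr\"odinger operator}

We first show that a potential exists as soon as the Lyapunov exponents of the pieces fit together. We write $u=k^2$, with $k\in\C_+$ for $u\notin[0,\infty)$.

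\begin{proposition}\label{core}
Assume \eqref{arith}. For $1\le j\le g$, let $A^j$ be a monotonic family with a window $I_j$. Let $\phi_j$ be real conformal maps near $I_j$, increasing on $I_j$, whose images $\phi_j(I_j)$ are disjoint intervals in $(-\infty,0)$ with union $K$. Let $L_*$ be a continuous function on $\C\setminus K$ such that:
\begin{enumerate}[(a)]
\item $L_*(\bar u)=L_*(u)$, $L_*=0$ on $[0,\infty)$, and $L_*$ is positive and harmonic elsewhere;
\item $L_*(k^2)-\Im k$ is bounded as $k\to\infty$ in $\C_+$;
\item $L_*\circ\phi_j=L_j$ near $I_j$, outside $I_j$.
\end{enumerate}
Then there is an analytic $V:\T^d\to\R$ such that each $A^j$ is conjugate on $I_j$, by $\phi_j$, to the Schr\"odinger family of $V$. Its Lyapunov exponent outside $K$ is $L_*$, its spectrum outside $K$ is $[0,\infty)$, and all solutions are bounded for $u>0$.
\end{proposition}

\begin{proof}
Take small disks $\Delta_j$ around $I_j$, and put $D_j=\phi_j(\Delta_j)$ and $D=\bigcup D_j$. Let $G_j$, $Z_j$, $\tm_j$, $\trho_j$ be given by Proposition~\ref{floquet}, regarded as functions of $u$. Choose $-\kappa_j^2\in\phi_j(I_j)$ with $\kappa_j>0$, and put
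\[
b_j(k)=\frac{k-i\kappa_j}{k+i\kappa_j},\qquad\beta_\gamma(k)=\prod_{l=1}^gb_l(k)^{\ip{\tm_l}\gamma}.
\]
Note that $\beta_\gamma(-k)=1/\beta_\gamma(k)$ and $\beta_\gamma(\infty)=1$.

\emph{The exterior model.} Near $\partial D_j$ we have $L_*=\trho_j\log|Z_j|$, and both $Z_j$ and $b_j$ wind once. So on $\{k\in\C_+:k^2\notin K\}$ there is a single-valued holomorphic function $\Omega$ with
\[
\Re\Omega(k)=-L_*(k^2)+\sum_l\trho_l\log|b_l(k)| .
\]
Its real part vanishes on $\R$, so it continues by reflection to $\{k:k^2\notin K\}$. Normalize $\Omega(0)=0$. Then $\Omega(\bar k)=-\overline{\Omega(k)}$ and $\Omega(-\bar k)=\overline{\Omega(k)}$, so $\Omega$ is odd. By (b),
\[
\Omega(k)=ik+\frac{\Omega_1}{ik}+O(k^{-3}),\qquad\Omega_1\in\R .
\]

Near $\partial D_j$, the functions $Z_j/b_j$ and $1/b_l$, $l\ne j$, are real functions of $u$ with winding number zero. Write them as $\pm e^{\eta_{jj}}$ and $\pm e^{\eta_{jl}}$ with real holomorphic $\eta_{jl}$. For $\theta\in\R^d$ put
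\[
\Xi_j(\theta)=\sum_l\ip{\tm_l}\theta\,\eta_{jl},\qquad
\hat G_j(\theta)=G_j(\theta)\diag\bigl(e^{\Xi_j(\theta)},\,-2ik\,e^{-\Xi_j(\theta)}\bigr).
\]
The functions $\Xi_j(\omega)$ and $-\Omega$ have the same real part and are real on the negative $u$-axis, so they coincide. Let $\partial$ be the derivative in $\theta$ in the direction $\omega$. Since $\partial G_j=0$, we obtain from this and \eqref{G}
\begin{equation}\label{hatGj}
\partial\hat G_j=-\Omega\,\hat G_j\sigma_3,\qquad
A^j_\gamma(\theta)\hat G_j(\theta)=\varepsilon^j_\gamma\,\hat G_j(\theta+\gamma)\,\beta_\gamma^{\sigma_3},
\end{equation}
with characters $\varepsilon^j$.

Consider scalar functions $f(k)$, holomorphic near $\{k:k^2\notin D\}\cup\{\infty\}$, such that
\begin{equation}\label{match}
\bigl(f(k),f(-k)\bigr)=n_j\hat G_j(\theta)\qquad\text{near }\partial D_j,\quad 1\le j\le g,
\end{equation}
with rows $n_j$ holomorphic near $\overline{D_j}$. Write $f(k)=r_1(k^2)+ikr_2(k^2)$. These functions correspond exactly to the admissible rows with $r_2(\infty)=0$ for
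\[
T=\begin{pmatrix}1&1\\ik&-ik\end{pmatrix}\hat G_j^{-1}\qquad\text{near }\partial D_j,
\]
and $f(\infty)=r_1(\infty)$. The matrix $T$ is real and has determinant one.

\emph{Vanishing.} Let $r$ be real and admissible with $r(\infty)=0$. The function
\[
\Phi(u)=\frac{f(k)f(-k)}{-2ik}=\frac{i\,(r_1^2+ur_2^2)}{2k}
\]
is $O(|u|^{-3/2})$ at $\infty$ and $O(|u|^{-1/2})$ at $0$. Near $\partial D_j$ it equals $n_jM_jn_j^\top$, where $M_j$ is the Weyl matrix of $A^j$. Cauchy's theorem outside $\overline D\cup[0,\infty)$ gives
\[
\sum_j\Bigl(-\frac1{2\pi i}\oint_{\partial D_j}\Phi\,du\Bigr)+\frac1{2\pi}\int_0^\infty\frac{r_1^2+ur_2^2}{\sqrt u}\,du=0 .
\]
All terms are nonnegative by Lemma~\ref{positive}. Hence $r=0$.

\emph{The potential.} By Lemma~\ref{RH}, there is a unique solution of \eqref{match} of the form
\[
f(k,\theta)=1+\frac{f_1(\theta)}{ik}+O(k^{-2}).
\]
It is analytic, and $f_1$ is real-valued. Uniqueness and the second identity in \eqref{hatGj} give
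\begin{equation}\label{automorphy}
f(k,\theta+\gamma)=\frac{f(k,\theta)}{\beta_\gamma(k)},\qquad n_j(\theta+\gamma)A^j_\gamma(\theta)=\varepsilon^j_\gamma n_j(\theta).
\end{equation}
Thus $f_1(\theta+\gamma)-f_1(\theta)$ is constant, and
\[
V=2\partial f_1+2\Omega_1
\]
is a real-valued analytic function on $\T^d$.

Since $\Omega$ is odd, the first identity in \eqref{hatGj} shows that \eqref{match} is preserved when $f$ and $n_j$ are replaced by $(\partial+\Omega)f$ and $\partial n_j$. Hence $(\partial+\Omega)^2f+(u-V)f$ satisfies \eqref{match}. By the choice of $V$, it is holomorphic and equal to zero at $\infty$. Therefore it vanishes, that is,
\begin{equation}\label{equation}
(\partial+\Omega)^2f=(V-u)f,\qquad\partial^2n_j=(V-u)n_j .
\end{equation}

Let $\hat N_j$ be the matrix with rows $n_j$ and $\partial n_j$, and put $f^{[1]}=(\partial+\Omega)f$. The function
\begin{equation}\label{wronskian}
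\frac{f(k)f^{[1]}(-k)-f(-k)f^{[1]}(k)}{-2ik}
\end{equation}
is holomorphic in $u$ outside $D$, tends to $1$ at $\infty$, and continues to $D_j$ as $\det\hat N_j$. So it is identically $1$. By \eqref{automorphy} and \eqref{equation}, $\hat N_j$ satisfies \eqref{lifted} for the Schr\"odinger family of $V$ on any cross-section. This gives the conjugacies.

Finally, fix $u\notin D$, $u\ne0$, and values of $\log b_l(k)$. By \eqref{automorphy}, the functions
\[
p_\pm(\theta)=f(\pm k,\theta)\prod_lb_l(k)^{\pm\ip{\tm_l}\theta}
\]
are defined on $\T^d$. By \eqref{equation} and \eqref{wronskian}, the Schr\"odinger equation has the solutions $e^{\pm x\Omega_0}p_\pm(\theta+x\omega)$, with Wronskian $-2ik$, where $\Omega_0=\Omega-\sum_l\trho_l\log b_l$. Since $\Re\Omega_0=-L_*(u)$, the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glue}]
By the Thouless formula, the map onto $\Pi_j$ is
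\[
\Theta_j(z)=\xi_j+i\int\log(z-t)\,d\nu_j(t)+ic_j,\qquad c_j\in\R,
\]
where $\nu_j$ has support $\Sigma_j$ and mass $\ip{m_j}\omega$. The function $L_j$ increases continuously to $\infty$ as we move away from $[e_j^-,e_j^+]$ along $\R$. So $\Pi_j$ contains half-neighborhoods of all points of its two walls above the heights $L_j(e_j^\pm)$. By \eqref{heights}, $\Pi_*$ is open. It is invariant under upward translations, and outside a bounded set it coincides with the quadrant $\{\Re w>\xi_0,\ \Im w>0\}$. Hence it is a simply connected domain.

Let $\Theta_*:\C_+\to\Pi_*$ be conformal with $\Theta_*(\infty)=\infty$. By reflection, $(\Theta_*-\xi_0)^2$ has a simple pole at $\infty$. After a real affine change of $u$, we have $\Theta_*(u)=\sqrt u+O(1)$, and $[0,\infty)$ corresponds to the base of the quadrant in \eqref{bigcomb}.

Choose windows $I_j=[x_j^-,x_j^+]\supset\Sigma_j$ such that the values $L_j(x_j^\pm)$ lie below the adjacent heights in \eqref{heights}. We check the hypothesis of Lemma~\ref{chart} for $\Theta_j$. Let $w$ be a limit point of $\Theta_j(z)$ as $z\to x\in\R$, with $x$ in a small neighborhood of $I_j$. Then $w\notin\Pi_j$. If $\Re w=\xi_j$, the formula for $\Theta_j$ forces $x\ge e_j^+$, and upper semicontinuity gives $\Im w\le L_j(x)<h_j$. The other wall is treated in the same way. So $w\notin\Pi_*$, and we obtain the maps $\phi_j=\Theta_*^{-1}\circ\Theta_j$.

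The rest of the boundary, apart from the base of the quadrant, consists of free sides:
\begin{itemize}
\item the left wall, from $i\infty$ down to $\Theta_1(x_1^-)$;
\item for $j<g$, the path from $\Theta_j(x_j^+)$ over the tip $\xi_j+ih_j$ to $\Theta_{j+1}(x_{j+1}^-)$;
\item the path from $\Theta_g(x_g^+)$ over the tip $ih_g$ to $0$.
\end{itemize}
They correspond to real intervals which join $-\infty$, $\phi_1(I_1),\dots,\phi_g(I_g)$ and $0$, in this order. Hence the even extension $L_*$ of $\Im\Theta_*$ satisfies (a)--(c) of Proposition~\ref{core}. That proposition and Proposition~\ref{invariants} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
Enlarge the window slightly so that $L'(x_\pm)\ne0$, and normalize $\xi_+=0$. Let $U$ be a thin rectangle over it. We form a domain $\Pi_*$ from $\Pi\cap\{\xi_-<\Re w<0\}$ and the quadrant $\{\Re w>0,\ \Im w>0\}$, with the following additions:
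\begin{itemize}
\item if $L'(x_+)>0$, the ray $\{it:t>1+\sup_UL\}$;
\item if $L'(x_+)<0$, the ray $\Pi\cap\{\Re w=0\}$;
\item if $L'(x_-)>0$, the ray $\Pi\cap\{\Re w=\xi_-\}$ and the half-strip
\[
\Pi_0=\{\xi_--\pi\rho<\Re w<\xi_-,\ \Im w>0\}.
\]
\end{itemize}
The last two rays are nonempty by \eqref{side}. As in the preceding proof, $\Pi_*$ is a simply connected domain which coincides with a quadrant outside a bounded set, and we normalize $\Theta_*$ in the same way.

By \eqref{side} and the monotonicity of $\Re\Theta$, we have $\Theta(U)\subset\Pi_*$. The limit points of $\Theta$ at the real side of $U$ lie outside $\Pi$, in the strip $\xi_-\le\Re w\le0$, at height at most $\sup_UL$. So they are outside $\Pi_*$, and Lemma~\ref{chart} applies to the given family. If $\Pi_0$ is present, it is the comb of the Jacobi family $a=1$, $b=0$ on $C_m$. Lemma~\ref{chart} applies to that family on a small window around $[-2,2]$, because $\Pi_*$ omits the line $\Re w=\xi_-$ below $\Theta(x_-)$.

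The rest of the boundary again consists of free sides and the base of the quadrant. We apply Proposition~\ref{core} to these one or two families, with $L_*=\Im\Theta_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corjacobi}]
For the potential of Theorem~\ref{glue}, the interval $[\phi_1(x_1^-),\phi_g(x_g^+)]$ is a proper window with density of states $\ip{m_1+\dots+m_g}\omega$. Apply Theorem~\ref{straight} and compose the conjugacies. For the last claim, the parts of the spectrum on the two sides of the gap are cut out by proper windows. Straighten both and glue them with the new height.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coramo}]
By \cite{BJ}, $L=\max(0,\log\lambda)$ on $\Sigma$. On a bounded gap, $L$ is strictly concave, and it is continuous up to the endpoints by the Thouless formula. So it has a maximum inside. On the two unbounded gaps it increases away from $\Sigma$. Thus the part of $\Sigma$ between two gaps is cut out by a proper window, and (a) follows from Theorem~\ref{straight}. Part (b) is Theorem~\ref{glue} with $g=1$, together with Proposition~\ref{invariants}.
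\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgaps}]
Take $m=(0,0,1)$, $a=1$ and $b=\lambda(\cos2\pi\theta_1+\frac12\cos2\pi\theta_2)$. Goldstein, Schlag and Voda \cite[Theorem~A(b) and the remark following it]{GSV} proved that for every Diophantine $(\omega_1,\omega_2)$ and all large $\lambda$, the spectrum of this operator is an interval. Herman's bound \cite{He} gives $L\ge\log(\lambda/2)>0$. Glue $g$ copies by Theorem~\ref{glue}. The result is not algebro-geometric, since such potentials have $L=0$ on the spectrum.
\end{proof}

\section{Necessity of the arithmetic condition}

Let $I$ be a window of the Schr\"odinger family of $V$, and let $\trho=\nu(I)$. Write $\mathcal G(z,\theta)$ for the diagonal Green function at $x=0$, with $\theta\in\T^d$, and $\mathcal G_0(z)$ for its mean over $\theta$. Then $\mathcal G_0=i\Theta'$ \cite{JM}. Consequently
\[
\zeta(z)=\exp\Bigl(\frac1\trho\int_{x_+}^z\mathcal G_0\Bigr)
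\]
is a constant multiple of $1/Z$, with $Z$ as in \eqref{Z}. For a disk $\Delta$ around $I$ and an integer $j\ge1$, put
\[
K_j(\theta)=\oint_{\partial\Delta}\mathcal G(z,\theta)\zeta(z)^j\,dz,\qquad
c_j=\oint_{\partial\Delta}\mathcal G_0(z)^2\zeta(z)^j\,dz .
\]
These quantities do not depend on $\Delta$. The functions $K_j$ are the obstruction to straightening.

\begin{lemma}\label{obstruction}
Suppose that the Schr\"odinger family is conjugate on $I$ to a Jacobi family with spectrum in $\phi(I)$. Then for every $j\ge1$ there is $C$ such that $|\hat K_j(\ell)|\le C|\ip\ell\omega|$ for all nonzero $\ell\in\Z^d$.
\end{lemma}

\begin{proof}
Let $P_+$ be the projection onto $E_+$ along $E_-$, and put $\tau_\gamma=\tr(P_+A_\gamma^{-1}\partial_zA_\gamma)$. Differentiating \eqref{conj} gives
\begin{equation}\label{tau}
\phi'(z)\tilde\tau_\gamma(\phi(z),\theta)=\tau_\gamma(z,\theta)+h(z,\theta+\gamma)-h(z,\theta),\qquad h=\tr(P_+N^{-1}\partial_zN).
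\end{equation}
The matrix $\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$ is both the $z$-derivative of the coefficient matrix of the Schr\"odinger system and the value of $A^{-1}\partial_zA$ for \eqref{jacobi}. The trace of its product with $P_+$ is $M_{11}$, the diagonal Green function. Therefore
\[
\tau_\gamma(z,\theta)=\int_0^{-\ip m\gamma/\rho}\mathcal G(z,\pi_m\theta+x\omega)\,dx,
\]
while $\tilde\tau_\gamma(u,\theta)$ is holomorphic outside $\phi(I)$ and is $O(1/u)$ at $\infty$.

By $\tilde L\circ\phi=L$ and the Thouless formula, $\zeta\circ\phi^{-1}$ is a constant multiple of $\exp(-\trho^{-1}\int\log(u-t)\,d\tilde\nu(t))$. So it is also holomorphic outside $\phi(I)$ and $O(1/u)$. Multiply \eqref{tau} by $\zeta^j$ and integrate over the boundary of a small disk around $I$. The left side gives zero.

We may assume that $m$ is primitive. Let $\theta$ and $\theta+\gamma$ range over a compact subset of $X$ which $\pi_m$ maps onto $C_m$. The terms with $h$ remain bounded. Thus the integrals of $K_j$ along orbit segments with both ends in $C_m$ are uniformly bounded. Hence so is $\int_0^xK_j(\theta+s\omega)\,ds$ for all $\theta\in\T^d$ and $x\in\R$. Take its $\ell$-th Fourier coefficient with $x=1/(2\ip\ell\omega)$.
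\end{proof}

\begin{lemma}\label{nonzero}
Let $I$ be proper, and suppose that $L$ has a maximum at a point $x_0$ of the gap containing $x_+$. Then $c_j\ne0$ for some $j\ge1$.
\end{lemma}

\begin{proof}
Take $\Delta$ small, and let $x_1\in(x_+,x_0)$ be the right endpoint of $\Delta\cap\R$. By Lemma~\ref{exterior}, $\zeta$ maps a neighborhood of $\partial\Delta$ conformally. The image of $\partial\Delta$ is a Jordan curve around $0$, whose only positive point is $\zeta(x_1)$.

We have $c_j=\trho\oint\mathcal G_0\,\zeta^{j-1}d\zeta$. If all these moments vanish, then $\mathcal G_0=f\circ\zeta$ near $\partial\Delta$, with $f$ holomorphic on and inside that curve. On $[x_1,x_0]$ the function $\zeta$ is positive and decreasing, so the identity continues analytically to $x_0$. But $\zeta'(x_0)=0$, whereas $\mathcal G_0'(x_0)=-L''(x_0)>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
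Write $|\ell|=\sum_i|\ell_i|$. There are $\beta>0$ and vectors $\ell_n$ with $|\ell_n|\to\infty$ and $|\ip{\ell_n}\omega|\le e^{-\beta|\ell_n|}$. Fix $\delta>0$ with $2\pi\delta<\beta$. Let $\mathcal B$ be the Banach space of real-valued functions on $\T^d$ with a bounded holomorphic extension to $\max_i|\Im\theta_i|<\delta$. The functions $v_n=\cos2\pi\ip{\ell_n}\theta$ satisfy $\|v_n\|_{\mathcal B}\le e^{2\pi\delta|\ell_n|}$.

The Mathieu potential $V_0=\cos2\pi\theta_1$ has an open first gap. Choose a proper window $I$ around its first band, a disk $\Delta$ around $I$, and $j$ with $c_j(V_0)\neq0$, by Lemma~\ref{nonzero}. For $V$ in a small ball $\mathcal U\subset\mathcal B$ around $V_0$, the interval $I$ is still a proper window, $\Delta$ is still a disk around it, and $c_j(V)\ne0$. The number $\trho$ is constant on $\mathcal U$ by gap labelling \cite{JM}.

Put $F_n(V)=\hat K_j(\ell_n)$. We compute the derivative of $F_n$ in the direction $v_n$. Let $\mathcal R(x)$ be the resolvent kernel at $(0,x)$. It decays exponentially, uniformly in $z\in\partial\Delta$ and $\theta$. Since $\ip{\ell_n}\omega\to0$, the derivative of $\mathcal G$ in the direction $v_n$ is
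\[
-\int_\R\mathcal R(x)^2v_n(\theta+x\omega)\,dx=-v_n(\theta)\,\partial_z\mathcal G(z,\theta)+o(1).
\]
By the Riemann--Lebesgue lemma, its $\ell_n$-th Fourier coefficient tends to $-\mathcal G_0'/2$. The derivative of $\zeta^j$ is bounded, and it is multiplied by $\hat{\mathcal G}(z,\ell_n)\to0$. The second derivatives are bounded uniformly in $n$, by the resolvent expansion and $|v_n|\le1$ on $\T^d$. Integration by parts gives $-\oint\mathcal G_0'\zeta^j\,dz=jc_j/\trho$, so
\begin{equation}\label{taylor}
F_n(V+tv_n)-F_n(V)=t\Bigl(\frac{j\,c_j(V)}{2\trho}+o(1)\Bigr)+O(t^2),
\end{equation}
where $o(1)$ refers to $n\to\infty$ and the last term is uniform in $n$.

For each integer $C$, consider the relatively closed set
\[
\mathcal U_C=\{V\in\mathcal U:\ |F_n(V)|\le Ce^{-\beta|\ell_n|}\text{ for all }n\}.
\]
If $V$ were an interior point, then $V+t_nv_n\in\mathcal U_C$ for $t_n=\epsilon e^{-2\pi\delta|\ell_n|}$ with a fixed small $\epsilon>0$. Since $2\pi\delta<\beta$, this contradicts \eqref{taylor} for large $n$. By Baire's theorem, some $V\in\mathcal U$ lies in no $\mathcal U_C$. By Lemma~\ref{obstruction}, this $V$ has the required property.
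\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.

\bibitem{BLY1} R. Bessonov, M. Luki\'c and P. Yuditskii, \emph{Reflectionless canonical systems, I. Arov gauge and right limits}, arXiv preprint (2020).

\bibitem{BLY2} R. Bessonov, M. Luki\'c and P. Yuditskii, \emph{Reflectionless canonical systems, II. Almost periodicity and character-automorphic Fourier transforms}, arXiv preprint (2020).

\bibitem{BJ} J. Bourgain and S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002), 1203--1218.

\bibitem{BF} V. Buslaev and A. Fedotov, \emph{On the difference equations with periodic coefficients}, arXiv:math-ph/0206020.

\bibitem{CG} K. Clancey and I. Gohberg, \emph{Factorization of Matrix Functions and Singular Integral Operators}, Birkh\"auser, 1981.

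\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Amer. Math. Soc., 2022.

\bibitem{DH} A. Douady and J. H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

\bibitem{Du} B. A. Dubrovin, \emph{Inverse problem for periodic finite-zoned potentials in the theory of scattering}, Funct. Anal. Appl. 9 (1975), 61--62.

\bibitem{DZZ} S. A. Dyachenko, D. Zakharov and V. Zakharov, \emph{Non-periodic one-gap potentials in quantum mechanics}, arXiv:1505.05806.

\bibitem{EY} A. Eremenko and P. Yuditskii, \emph{Comb functions}, Contemp. Math. 578 (2012), 99--118.

\bibitem{FK} A. Fedotov and F. Klopp, \emph{The monodromy matrix for a family of almost periodic Schr\"odinger equations in the adiabatic case}, arXiv:math/9707229.

\bibitem{GSV} M. Goldstein, W. Schlag and M. Voda, \emph{On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling}, Invent. Math. 217 (2019), 603--701; arXiv:1708.09711.

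\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{Analyse semi-classique pour l'\'equation de Harper}, M\'em. Soc. Math. France 34 (1988).

\bibitem{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983), 453--502.

\bibitem{Ho} H. Hochstadt, \emph{On the determination of a Hill's equation from its spectrum}, Arch. Rational Mech. Anal. 19 (1965), 353--362.

\bibitem{HR} I. Hur and C. Remling, \emph{Ergodic Jacobi matrices and conformal maps}, Math. Phys. Anal. Geom. 15 (2012), 121--162.

\bibitem{Jo} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986), 54--78.

\bibitem{JM} R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. 84 (1982), 403--438.

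\bibitem{Ko} S. Kotani, \emph{Construction of KdV flow I. Tau function via Weyl function}, arXiv:1803.03056.

\bibitem{KN} I. Krichever and S. P. Novikov, \emph{Periodic and almost-periodic potentials in inverse problems}, Inverse Problems 15 (1999), R117--R144.

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of Hill's operator}, Math. USSR-Sb. 26 (1975), 493--554.

\bibitem{SW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985), 5--65.

\bibitem{SY} M. Sodin and P. Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. 7 (1997), 387--435.

\bibitem{YZ} J. You and Q. Zhou, \emph{Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications}, Comm. Math. Phys. 323 (2013), 975--1005.

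\bibitem{ZKX} S. Zhang, S. Kotani and J. Xu, \emph{Construction of Toda flow via Sato--Segal--Wilson theory}, arXiv:2412.14463.

\bibitem{Zh} X. Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. 20 (1989), 966--986.

\end{thebibliography}

\end{document}
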